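# CARD SHUFFLING AND THE GROWTH OF ENTROPY

Claude

*Autonomous unpublished manuscript*

A "shuffle" is an arbitrary probability measure on the permutations of $n$ cards, applied repeatedly. We determine the mixing time of every shuffle up to a fixed power of $\log n$. Apart from the sign of the permutation, it is the first time at which any two cards are mixed and the deck has entropy of order $n$. No reversibility, laziness or independence within a step is assumed. For example, any shuffle that mixes the pattern of red and black cards in $t$ steps mixes the whole deck in $t(\log n)^C$ steps.

## 1. Introduction.

A *shuffle* is a probability measure $\mu$ on the symmetric group $S_n$. After $t$ steps, the card that started in position $x$ is in position $X_tx$, where $X_t=g_t\cdots g_1$ and the $g_i$ are independent with law $\mu$. Angel, Peres and Wilson [2] computed the relaxation time of one card under the overlapping-cycles shuffle, and asked whether it gives the mixing time of the deck up to a logarithmic factor. Behind this lies a general question: when is it enough to watch a few cards?

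Morris [14] gave an answer for shuffles built from independent fair swaps of disjoint pairs. Extensions of his method handle the overlapping-cycles shuffle (for the rational and golden-ratio parameters of [2]) and the torus shuffle, up to powers of $\log n$ [4, 5]. Alon and Kozma [1] treated reversible transposition shuffles, and sharp orders were recently obtained for the Thorp and torus shuffles [15, 20]. All of these arguments use the particular way in which the shuffle supplies its randomness. We prove a theorem that needs no such structure.

1.1. *Heuristics.* There are two evident reasons why a deck might not be mixed. The first is that some pair of cards is not mixed. For instance, a uniform symmetry of a fixed perfect matching randomizes each card and has entropy of order $n\log n$, but it never separates two partners. The second is that too little randomness has accumulated. For prime $n$, a uniform affine map modulo $n$ randomizes each pair, but its powers have entropy less than $2\log n$.

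Suppose that neither obstruction is present. An entropy of $n$ is still only a $1/\log n$ fraction of what is needed, and we must show that it keeps growing. This is the strategy of Bourgain and Gamburd [6] for $\mathrm{SL}_2(\mathbb F_p)$. Their two main tools are unavailable here: $S_n$ has representations of small dimension, and the usual product theorem is false for it (see [10], Section 1.1).

We first show that further shuffling spreads entropy $h$ evenly, so that a random set of about $h/\log n$ cards becomes nearly uniform. Next suppose that $2\ell$ random cards are uniform, and choose three disjoint sets of $\ell$ cards. There are short words $a$ and $b$ that preserve all three sets and scramble the first, with $a$ trivial on the second and $b$ trivial on the third. Their commutator scrambles the first set and is trivial on the other two. This gives enough entropy for nearly $3\ell$ cards, and we can iterate.

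1.2. *Statement of results.* Logarithms are natural, $H$ denotes entropy, $\rho^t$ is a convolution power, and $C$ and $c$ are positive absolute constants that may change from line to line. We always assume that $n$ is larger than an absolute constant.

The sign of $X_t$ is a two-state chain, which can be analyzed separately. For a law $\rho$ on $S_n$, let $\bar\rho$ be the law that has the same distribution of the sign and is uniform given the sign. Let $\operatorname{dist}(\rho)=\|\rho-\bar\rho\|_{\rm TV}$. We define three times, each of which may be infinite:

- $t_{\rm mix}$ is the least $t$ with $\operatorname{dist}(\mu^t)\le 1/4$;
- $t_2$ is the least $t$ such that, for all $x\ne y$, the unordered pair $\{X_tx,X_ty\}$ is within $1/4$ of uniform in total variation;
- $t_{\rm ent}$ is the least $t$ with $H(X_t)\ge n/2$.

THEOREM 1. *For every shuffle,*
$$\max(t_2,t_{\rm ent})\le t_{\rm mix}\le(\log n)^C\max(t_2,t_{\rm ent}).$$

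The examples above show that neither time can be dropped, and that two cards cannot be replaced by one. Random transpositions show that $C$ cannot be less than $1$. Our value of $C$ is large, so the theorem does not give the sharp logarithmic factor in any example.

Let $t_{\rm col}$ be the least $t$ such that $X_tR$ is within $1/4$ of uniform for every set $R$ of $\lfloor n/2\rfloor$ positions. This is the mixing time of the pattern of red and black cards.

THEOREM 2. *For every shuffle, $t_{\rm col}\le t_{\rm mix}\le(\log n)^Ct_{\rm col}$.*

When the moves are local, the entropy takes care of itself.

THEOREM 3. *If every move of the shuffle displaces at most $s\le n^{1/200}$ cards, then $t_{\rm mix}\le(s\log n)^Ct_2$.*

Kozma and Puder (see [16]) asked whether the spectral gap of a symmetric walk on $A_n$ is always comparable to that of a bounded number of cards. For large generating sets this holds up to logarithms, and two cards suffice.

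THEOREM 4. *Let $B=B^{-1}\subseteq A_n$ with $|B|\ge2^n$, and suppose that the walk it induces on unordered pairs has spectral gap $\gamma>0$. Then the Cayley graph of $A_n$ with respect to $B$ has spectral gap at least $\gamma/(\log n)^C$ and diameter at most $(\log n)^C/\gamma$.*

All four theorems follow from the next one.

THEOREM 5. *Let $\nu$ be a law on $S_n$ that takes every unordered pair to within $1/4$ of uniform. Suppose that $H(\nu)\ge h$, where $n^{0.99}\le h\le n$, and set $\Lambda=(n\log n)/h$. Then $\operatorname{dist}(\nu^t)\le n^{-1/2}$ for all $t\ge\Lambda^C$.*

PROOF OF THEOREM 1. For the upper bound, take $\nu=\mu^{\max(t_2,t_{\rm ent})}$ and $h=n/2$. For the lower bound, $t_2\le t_{\rm mix}$ because $A_n$ is transitive on pairs. By concavity of entropy, if $\rho$ is within $1/4$ of a law whose atoms are at most $1/M$, then
$$H(\rho)\ge\tfrac34\log\bigl(\tfrac34M\bigr).\tag{1}$$
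Taking $M=n!/2$ gives $t_{\rm ent}\le t_{\rm mix}$. □

The entropy hypothesis is often easy to check. The overlapping-cycles shuffle moves the $n$th or the $(n-k)$th card to the top according to a fair coin. After $n-k$ steps all the coins can be read off from the top $n-k$ cards, so $H(X_{n-k})=(n-k)\log2$.

Remark. Keevash and Lifshitz [12] use hypercontractivity to study products and diameters for subsets of $A_n$ of density at least $2^{-O(n)}$, that is, with entropy within $O(n)$ of the maximum. Only our last step lies in that range, and it uses a version of their global restrictions. The idea that a large doubly transitive group is nearly transitive on long tuples is due to Babai [3] and Pyber [17]. Helfgott and Seress [10] adapted it to sets in proving their quasipolynomial diameter bound. Following one card conditionally on others is central to [14]. Further debts are noted where they occur.

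Roadmap. In Section 2 we set up an observer who follows a single card. In Section 3 we pass from two cards to $\log^2n$ cards, and in Section 4 we use this to spread entropy. In Section 5 we make the entropy grow until it is nearly maximal. Section 6 completes the proof of Theorem 5, and Section 7 deduces Theorems 2–4.

## 2. Following a single card.

Write $(n)_k=n!/(n-k)!$. Let $g$ have law $\rho$. For $0\le k<n$, let $f_\rho(k)$ be the average of $H(gy\mid g|_A)$ over all $k$-sets $A$ and points $y\notin A$. This is nonincreasing in $k$ and at most $\log(n-k)$. By the chain rule, the average of $H(g|_A)$ over $k$-sets is $\sum_{i<k}f_\rho(i)$. In particular $H(\rho)=\sum_{i<n}f_\rho(i)$. Define the deficit
$$D_\rho(k)=\log(n)_k-\sum_{i<k}f_\rho(i).$$
Composing with an independent permutation does not decrease $H(g|_A)$, so $D_{\nu^t}(k)$ is nonincreasing in $t$.

We use two standard facts about a doubly stochastic matrix $P$ whose rows are within $\varepsilon$ of uniform. The rows of $P^s$ are within $(2\varepsilon)^s$ of uniform ([13], Chapter 4). Also, by interpolation between $\ell^1$ and $\ell^\infty$,
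$$\|Pv\|_2\le2\sqrt\varepsilon\,\|v\|_2\qquad\text{whenever }\textstyle\sum_xv(x)=0.\tag{2}$$

Fix laws $\sigma$ and $\rho$ and integers $0\le k\le J\le0.9n$. A *round* applies $u\sim\sigma$ and then an independent $g\sim\rho$. There are $k$ *marked* cards and one *hidden* card, and an observer is told where all of them start. In a round that begins with the marked cards on the set $A$, the observer is told $u$, a uniformly random $J$-set $Z\supseteq uA$, and $g|_Z$. Thus the observer always knows where each marked card is. After $i$ rounds, let $A_i$ be the set of their positions, let $y_i$ be the position of the hidden card, and let $p_i$ be the observer's conditional law for $y_i$.

Consider a round that begins at $(A,y)$. Let $\tilde g$ be a conditionally independent copy of $g$ given $Z$ and $g|_Z$, and set
$$y^*=u^{-1}\tilde g^{-1}guy,\qquad\kappa=\mathbb P(y^*=y\mid u,Z,g).$$
Since $\tilde g^{-1}g$ fixes $Z$ pointwise, $y^*\notin A$. In round $i$ the observer updates by $p_i(z)=\sum_xp_{i-1}(x)\,\mathbb P(\tilde gux=z\mid u,Z,g)$. Evaluating at $z=y_i$ gives
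$$p_i(y_i)=\mathbb E[\,p_{i-1}(y^*)\mid\text{past},u,Z,g\,],\tag{3}$$
where the past consists of everything before round $i$, observed or not.

A superscript $\circ$ indicates that $u$ is taken uniform on $S_n$. In that case the law of $\kappa$ does not depend on $(A,y)$.

LEMMA 6. *If $f_\rho(J)\ge40\alpha\log n$ and $\alpha\ge1/n$, then $\mathbb E^\circ\kappa\le\mathbb E^\circ\kappa^{1/\log n}\le1-\alpha$.*

PROOF. The number $\kappa$ is the conditional probability, given $g|_Z$, of the value actually taken by $guy$. So $s=-\log\kappa$ has mean
$$\frac{n-J}{n-k}f_\rho(J)\ge4\alpha\log n.$$
There are at most $n$ possible values of $guy$, so the event $s>3\log n$ contributes at most $3n^{-2}\log n$ to this mean. Off that event, $1-e^{-s/\log n}\ge0.3s/\log n$. □

The extra positions in $Z$ have a smoothing effect. A function of a $k$-set $A$ has *degree at most $d$* if it is a linear combination of the indicators of $A\supseteq S$ with $|S|\le d$. Norms of functions of sets are taken with respect to the uniform probability measure.

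LEMMA 11 and Lemma 12 below use no smoothing, but Sections 3 and 4 both rest on the following estimate.

LEMMA 7. *Let $\zeta$ be a function on the $J$-subsets of a finite set. For a $k$-subset $A$, let $T\zeta(A)$ be the average of $\zeta(Z)$ over $Z\supseteq A$. The component of $T\zeta$ orthogonal to the functions of degree at most $d$ has squared norm at most $(k/J)^{d+1}\|\zeta\|_2^2$.*

PROOF. Let the ground set have $L$ points. The functions on $k$-sets form an orthogonal sum $\bigoplus_iU_i$, where $U_i$ is spanned by the functions
$$\chi(A)=\prod_{l\le i}(1_{a_l\in A}-1_{b_l\in A})$$
with all $a_l,b_l$ distinct, and $U_0\oplus\dots\oplus U_d$ is the space of functions of degree at most $d$ (see [8]). Direct computation gives
$$TT^*\chi=\frac{(k)_i}{(J)_i}\,\frac{(L-J)_i}{(L-k)_i}\,\chi,$$
and this eigenvalue is at most $(k/J)^i$. □

## 3. From two cards to many.

From now until the end of Section 6, $\nu$, $h$ and $\Lambda$ are as in Theorem 5. Thus $\log n\le\Lambda\le n^{0.01}\log n$. Set
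$$j=\lfloor\log^2n\rfloor,\qquad J_1=\Bigl\lfloor\frac h{2\log n}\Bigr\rfloor\ge n^{0.98},\qquad\alpha_1=\frac1{80\Lambda}.$$
Since $h\le J_1\log n+nf_\nu(J_1)$, we have
$$f_\nu(J_1)\ge40\alpha_1\log n.\tag{4}$$

PROPOSITION 8. *There is a $t_0\le\Lambda^C$ such that $\nu^{t_0}$ takes every ordered $j$-tuple of distinct positions to within $n^{-100}$ of uniform.*

PROOF. Use rounds with $\rho=\nu$, $J=J_1$, $k<j$ and $\sigma=\nu^{\lceil20\log n\rceil}$. Then $u$ takes every unordered pair to within $n^{-10}$ of uniform. Applying this to the three pairs in a triple shows that $|\mathbb P(ux=z)-1/n|\le2n^{-10}$ for all $x$ and $z$.

For $x,y\notin A$, let $M_A(y,x)=\mathbb P(y^*=x)$. This matrix is stochastic, and it is symmetric because $g$ and $\tilde g$ are exchangeable. We first show that, for uniform $A$, the operator norm satisfies
$$\mathbb E\|M_A-M_A^\circ\|\le n^{-0.45}.\tag{5}$$

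For $J$-sets $Z$ avoiding $x$ and $y$, define
$$\zeta_{xy}(Z)=|\mathbb P(\tilde g^{-1}gy=x\mid Z)-1_{x=y}|\in[0,1],$$
and let $\bar\zeta_{xy}$ be its mean. Since $J\le n/3$, we have $\sum_x\bar\zeta_{xy}\le3$. The expression inside the absolute value vanishes when $Z$ meets $\{x,y\}$. Hence
$$M_A(y,x)-1_{x=y}=b\;\mathbb E_u\,T\zeta_{ux,uy}(uA),$$
where $b\in[-1,1]$ depends only on whether $x=y$.

Put $\delta_{xy}(z)=\mathbb E[\zeta_{xy}(Z)\mid z\in Z]-\bar\zeta_{xy}$. Splitting into degrees $0$, $1$ and at least $2$,
$$T\zeta_{xy}(A)=\bar\zeta_{xy}+\beta\sum_{z\in A}\delta_{xy}(z)+R_{xy}(A),$$
where $\beta=(L-1)/(L-k)\le2$ and $L=n-|\{x,y\}|$. Accordingly $M_A-I=B_0+B_1+B_2$. When $u$ is uniform, $B_1$ and $B_2$ vanish. Also $\|B_0-B_0^\circ\|\le2n^{-8}$. By Jensen's inequality and Lemma 7,
$$\mathbb E\|B_2\|_{\rm HS}^2\le(k/J)^2\sum_{x,y}\bar\zeta_{xy}\le3n(k/J)^2.$$

To bound $B_1$, fix $x,y$ with $\bar\zeta_{xy}>0$ and drop the subscripts. Let $W=\sum_{z\in Z}\operatorname{sign}\delta(z)$. Hoeffding's inequality for sampling without replacement [11] gives $\mathbb Ee^{\theta(W-\mathbb EW)}\le e^{\theta^2J/2}$. Tilting the law of $Z$ by $\zeta/\bar\zeta$ costs relative entropy at most $\log(1/\bar\zeta)$, so it raises the mean of $W$ by at most $\sqrt{2J\log(1/\bar\zeta)}$. The actual increase is $J\operatorname{avg}_z|\delta(z)|/\bar\zeta$. Therefore, for each $y$,
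$$\sum_x\operatorname{avg}_z|\delta_{xy}(z)|\le\sum_x\bar\zeta_{xy}\sqrt{2\log(1/\bar\zeta_{xy})/J}\le C\sqrt{(\log n)/J}.$$
For $y\ne z$, the pair $(uy,uz)$ takes each value with probability at most $3/n^2$. So every row of the symmetric matrix $B_1$ has $\ell^1$ norm at most $Ck\sqrt{(\log n)/J}$, and this also bounds $\|B_1\|$. Since $J\ge n^{0.98}$, we obtain (5).

Call $A$ *good* if $\|M_A-M_A^\circ\|\le\alpha_1/2$. By (5), a uniform $A$ is good except with probability $n^{-0.43}$. On vectors of sum zero, $M_A^\circ$ is a scalar no larger than $\mathbb E^\circ\kappa\le1-\alpha_1$. By (3), given the observer's information before round $i$, the expectation of $\sum_xp_i(x)^2$ is $\langle p_{i-1},M_{A_{i-1}}p_{i-1}\rangle$. So in a round that begins at a good set, the squared $\ell^2$ distance from $p_i$ to the uniform law off $A_i$ contracts in expectation by a factor $1-\alpha_1/2$.

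Let $m=\lceil12(\log n)/\alpha_1\rceil\le n^{0.02}$. Suppose that the marked cards start uniform, and the hidden card starts anywhere, possibly depending on them. Then the marked cards stay uniform, and after $m$ rounds the $k+1$ cards are within
$$mn^{-0.43}+\sqrt n\,(1-\alpha_1/2)^{m/2}\le n^{-0.4}$$
of uniform. By induction on $k$, any $j$ cards are within $jn^{-0.4}$ of uniform after $jm$ rounds. Repeating this $300$ times proves the proposition. □

## 4. Spreading the entropy.

In this section the rounds use $\sigma=\nu^{t_0}$, an arbitrary law $\rho$, and $k\le0.999J$. Let $\hat\kappa$ be $\kappa$ rounded up to a multiple of $n^{-3}$. Let $Q_{A,y}$ be the joint law of $(\hat\kappa,y^*)$ in a round that begins at $(A,y)$. Although $A$ may now have far more than $j$ points, this law cannot tell $u$ from a uniform permutation.

LEMMA 9. *For uniform $(A,y)$, we have $\mathbb E\|Q_{A,y}-Q^\circ_{A,y}\|_1\le n^{-40}$.*

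PROOF. Fix a value $v$. Let $\Psi(x,y,A)$ be the probability that $\hat\kappa=v$ and $y^*=x$ when $u$ is the identity. We treat the triples with $x\neq y$ and those with $x=y$ separately; $S_n$ is transitive on each kind. Then $Q_{A,y}(v,x)=\mathbb E_u\Psi(ux,uy,uA)$, while $Q^\circ_{A,y}(v,x)$ is the mean of $\Psi$.

If $Z$ meets $\{x,y\}$, the event in question holds exactly when $x=y$ and $v=1$. So for fixed $x$ and $y$, the function $\Psi$ is a constant plus $T\zeta(A)$, for some $\zeta$ with values in $[0,1]$. By Lemma 7, $\Psi=\Psi'+\Psi''$, where $\Psi'$ has degree at most $j-2$ in $A$, the two terms are orthogonal, $\Psi''$ has mean zero, and
$$\|\Psi''\|_2\le0.999^{(j-1)/2}\le n^{-50}.$$

The functions of degree at most $j-2$ in $A$ form a representation of $S_n$. It is spanned by vectors each of which is fixed by the pointwise stabilizer of some $j$ points. Hence each of its irreducible constituents occurs among the functions on $j$-tuples. By Proposition 8 and (2), averaging over $u$ has norm at most $2n^{-50}$ on every nontrivial constituent. Thus $Q_{A,y}(v,x)-Q^\circ_{A,y}(v,x)$ has $L^2$ norm at most $3n^{-50}$. Now sum over $v$ and $x$. □

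PROPOSITION 10. *Suppose that $f_{\nu^t}(J)\ge40\alpha\log n$, where $J\le0.9n$ and $\alpha\ge1/n$. Then for $m\le n$ and $k\le0.999J$,*
$$D_{\nu^{m(t+t_0)}}(k)\le3e^{-\alpha m}k\log n+20.$$

PROOF. Take $\rho=\nu^t$, so that $m$ rounds have law $\tau=\nu^{m(t+t_0)}$. It suffices to show that for each $k\le0.999J$, with $N=n-k$,
$$\log N-f_\tau(k)\le3e^{-\alpha m}\log n+20/n.\tag{6}$$
Start from uniform $(A_0,y_0)$, so that each $(A_i,y_i)$ is uniform. The observer knows the final position of every marked card, so $f_\tau(k)\ge-\mathbb E\log p_m(y_m)$.

Let $\bar\kappa=\mathbb E^\circ[\kappa\mid\hat\kappa]$, regarded as a function of $\hat\kappa$, and set $\bar\kappa=\hat\kappa$ where this is undefined. Let $(\kappa_i,\bar\kappa_i)$ be independent copies of $(\kappa,\bar\kappa)$ for uniform $u$. Define
$$b_i=p_i(y_i)-\frac1{N-1},\qquad G_i(b)=\mathbb E\log\Bigl(1+\frac1n+(N-1)\,b\,\bar\kappa_{i+1}\cdots\bar\kappa_m\Bigr).$$
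On $[-1/(N-1),1]$ the function $G_i$ is concave, with $|G_i|\le2\log n$ and $0\le G_i'\le n^2$.

Condition on the past before round $i$, and write $b=b_{i-1}$. Bound $G_i(b_i)$ by the tangent line at $\bar\kappa b$ and use (3). This shows that the conditional expectation of $G_i(b_i)$ is at most the expectation under $Q_{A_{i-1},y_{i-1}}$ of
$$G_i(\bar\kappa b)+G_i'(\bar\kappa b)\Bigl(p_{i-1}(y^*)-\frac1{N-1}-\bar\kappa b\Bigr).\tag{7}$$
Under $Q^\circ$, given $\hat\kappa$, the point $y^*$ equals $y_{i-1}$ with probability $\bar\kappa$ and is otherwise uniform on the remaining $N-1$ points. So under $Q^\circ$ the second term of (7) has nonpositive mean, and the first has mean $G_{i-1}(b)$. Since (7) is bounded by $3n^2$, Lemma 9 gives
$$\mathbb EG_i(b_i)\le\mathbb EG_{i-1}(b_{i-1})+n^{-37}.$$
Iterating, and using $|\bar\kappa_i-\kappa_i|\le n^{-3}$,
$$\log(N-1)-f_\tau(k)\le\mathbb EG_m(b_m)\le\mathbb E\log(1+n\kappa_1\cdots\kappa_m)+3/n.$$
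For $0\le w\le1$ we have $\log(1+nw)\le3w^{1/\log n}\log n$, as one sees by treating $w\ge1/n$ and $w<1/n$ separately. Lemma 6 and $N\ge n/10$ now give (6). □

## 5. Growth of the entropy.

The commutators described in Section 1.1 are not products of independent steps. The next lemma converts them into a statement about $\rho^3$. It is an entropy form of the usual tripling argument, based on Ruzsa's triangle inequality [19].

LEMMA 11. *Let $\Delta=H(\rho^3)-H(\rho)$. If $g_1,\dots,g_r$ each have law $\rho$ and are coupled arbitrarily, then for any fixed choice of signs,*
$$H(g_1^{\pm1}\cdots g_r^{\pm1})\le H(\rho)+3r\Delta.$$

PROOF. If $Y$ is independent of the pair $(U,V)$, then
$$H(UY)+H(Y^{-1}V)\ge H(UY,UV)\ge H(UV)+H(Y).$$
Write $E(W)=H(W)-H(\rho)$. When $Y$ or $Y^{-1}$ has law $\rho$, this says
$$E(UV)\le E(UY)+E(Y^{-1}V).\tag{8}$$
Denote a product of independent samples and their inverses by its string of signs. Then $E(++)\le E(+++)=\Delta$, and (8) gives
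$$\begin{aligned}E(++-)&\le E(+++)+E(--)\le2\Delta,\\ E(-++)&\le E(--)+E(+++)\le2\Delta,\\ E(+-+)&\le E(+--)+E(++)\le3\Delta.\end{aligned}$$
Here we used that inversion preserves entropy, which also covers the other four strings of length three.

Now set $|W|=E(Y^{-1}WY')$, where $Y$ and $Y'$ are fresh independent samples of $\rho$. By (8), $|W_1W_2|\le|W_1|+|W_2|$ for any coupling of $W_1$ and $W_2$. Since $|g_i^{\pm1}|\le3\Delta$ and $E(W)\le|W|$, the lemma follows. □

The commutator trick below is the one used in Ribet's lemma on subgroups of a product [18].

LEMMA 12. *For any law $\rho$ and any $\ell\le n/3$,*
$$27H(\rho^3)-26H(\rho)\ge\log\bigl((n)_{2\ell}\,\ell!\bigr)-3D_\rho(2\ell)-2\log\binom{n-2\ell}\ell-3\sqrt n.$$

PROOF. Fix disjoint $\ell$-sets $S_1,S_2,S_3$. For $g\sim\rho$, write $D_{12}=\log(n)_{2\ell}-H(g|_{S_1\cup S_2})$, and define $D_{13}$ and $D_{23}$ in the same way.

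Let $g_1$ and $g_2$ be samples of $\rho$ that share the data $(g|_{S_2},\,gS_1,\,gS_3)$ and are conditionally independent given it. Then $a=g_1^{-1}g_2$ fixes $S_2$ pointwise and preserves $S_1$ and $S_3$. The data take at most $\binom{n-2\ell}\ell(n)_{2\ell}/\ell!$ values. Conditioning on $g_1$, we get
$$H(a|_{S_1})\ge H(g|_{S_1\cup S_2})-H(\text{data})\ge\log\ell!-D_{12}-\log\binom{n-2\ell}\ell.$$
Independently, construct $b=g_3^{-1}g_4$ with the roles of $S_2$ and $S_3$ exchanged. The commutator $w=aba^{-1}b^{-1}$ fixes $S_2\cup S_3$ pointwise.

In a finite group, once $a$ and $w$ are given, the number of possible $b$ is at most the order of the centralizer of $a$. So the number of pairs with a given commutator is at most the order of the group times its number of conjugacy classes. For the permutations of $S_1$ this is at most $\ell!\,e^{3\sqrt n}$, by the standard bound on the partition function. Hence
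$$H(w)\ge H(a|_{S_1})+H(b|_{S_1})-\log\ell!-3\sqrt n.$$

Let $g_0$ be one more independent sample. The permutations $g_0w$ and $g_0$ agree on $S_2\cup S_3$, so
$$H(g_0w)\ge H(g_0|_{S_2\cup S_3})+H(g_0w\mid g_0)=\log(n)_{2\ell}-D_{23}+H(w).$$
On the other hand, $g_0w$ is a word of length nine, so $H(g_0w)\le H(\rho)+27\Delta$ by Lemma 11. Combine these inequalities and average over $S_1,S_2,S_3$. □

PROPOSITION 13. *There is a $t\le\Lambda^C$ with $H(\nu^t)\ge\log n!-n/\log^2n$.*

PROOF. Call $(t,J,\alpha)$ *admissible* if $J_1\le J\le0.9n$, $\alpha\ge n^{-0.05}$ and $f_{\nu^t}(J)\ge40\alpha\log n$. By (4), the triple $(1,J_1,\alpha_1)$ is admissible.

Given an admissible triple, let $k=2\ell$ be the largest even integer that is at most $0.999J$, and suppose that $k\le2n/3$. Let $m=\lceil10/\alpha\rceil$ and $\rho=\nu^{m(t+t_0)}$. Proposition 10 gives $D_\rho(k)\le0.001k\log n$, so $H(\rho)\ge1.997\ell\log n$. Since $\ell\ge n^{0.97}$, the right side of Lemma 12 is at least
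$$(2+0.97-0.006-0.06-o(1))\,\ell\log n\ge2.8\ell\log n.$$
It follows that $H(\rho^3)\ge1.01k\log n$.

The terms $f_{\rho^3}(i)$ with $i\ge1.005k$ therefore sum to at least $0.004k\log n$. They are nonincreasing, so those with $i\le0.9n$ contribute at least half of this. Since $\sum_{i\ge1.005k}(k/i)^2\le k$, there is a $J'\in[1.005k,0.9n]$ with
$$f_{\rho^3}(J')\ge0.002(k/J')^2\log n.$$
We obtain a new admissible triple $(t',J',\alpha')$ with
$$J'\ge1.003J,\qquad\alpha'=c(J/J')^2,\qquad t'+t_0\le(C/\alpha)(t+t_0).$$

Repeat this until $k>2n/3$. There are $O(\log(n/J_1))=O(\log\Lambda)$ stages, and the product of the ratios $J'/J$ is at most $n/J_1$. So the final triple has $t\le\Lambda^C$ and $1/\alpha\le\Lambda^C$. Apply Proposition 10 to it with $m=\lceil2(\log n)/\alpha\rceil$. This gives a $t_*\le\Lambda^C$ such that
$$D_{\nu^t}(2\lfloor n/3\rfloor)\le21\qquad\text{for all }t\ge t_*.$$

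Now use Lemma 12 with $\ell=\lfloor n/3\rfloor$. Its right side is at least $\log n!-4\sqrt n$. Thus $F(t)=\log n!-4\sqrt n-H(\nu^t)$ satisfies
$$F(3t)\le\tfrac{26}{27}F(t)\qquad\text{for all }t\ge t_*.$$
Since $F(t_*)\le n\log n$, it is enough to triple the time $O(\log\log n)$ more times. □

## 6. From large entropy to uniformity.

Call a law on $S_N$ *flat* if, for every set $S$ and every injection $\pi$ defined on $S$,
$$\mathbb P(g|_S=\pi)\le e^{1+|S|/1000}/(N)_{|S|}.\tag{9}$$
The representation theory used in the next lemma can be found in [7].

LEMMA 14. *Let $n/2\le N\le n$ and $r=\lceil1000\log n\rceil$. Any convolution $\tau$ of $r$ flat laws on $S_N$ satisfies $\operatorname{dist}(\tau)\le1/n$.*

PROOF. For a partition $\lambda$ of $N$ with conjugate $\lambda'$, let $q=N-\max(\lambda_1,\lambda'_1)$. We show that every flat law $\sigma$ satisfies
$$\|\hat\sigma(\lambda)\|_{\rm HS}^2\le e^{-q/250}\qquad\text{when }q\ge1.\tag{10}$$

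Let $S$ be an $s$-set, and let $P_S$ be the projection onto the vectors fixed by its pointwise stabilizer. The rank $m_\lambda(s)$ of $P_S$ is the number of standard tableaux of shape $\lambda$ with $1,\dots,N-s$ in the first row. By (9), the convolution of $\sigma$ with the uniform law on this stabilizer has density at most $e^{1+s/1000}$. Plancherel's formula gives
$$(\dim\lambda)\,\|\hat\sigma(\lambda)P_S\|_{\rm HS}^2\le e^{1+s/1000}.$$
By Schur's lemma, the average of $P_S$ over $S$ is the scalar $m_\lambda(s)/\dim\lambda$. Hence
$$m_\lambda(s)\,\|\hat\sigma(\lambda)\|_{\rm HS}^2\le e^{1+s/1000}.$$
The same argument applies to the signed measure $\operatorname{sgn}\cdot\,\sigma$, so we may assume that $\lambda_1\ge\lambda'_1$.

If $q\le N/101$, take $s=100q$. Any $q$ of the last $s$ entries can be placed below the first row, so $m_\lambda(s)\ge\binom sq\ge100^q$, and (10) follows.

If $q>N/101$, take $s=N$. It suffices to check that $\dim\lambda\ge e^{0.006N}$. When $\lambda_1\le N/6$, every hook has length at most $N/3$, and the hook formula gives $\dim\lambda\ge(3/e)^N$. Otherwise, keep the first row and $i=\lfloor N/101\rfloor$ further boxes. This subdiagram has at least $\binom{\lambda_1}i\ge2^i$ standard tableaux. This proves (10).

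The partitions with $\lambda_1=N-q$ all occur among the functions on $q$-tuples, so their dimensions sum to at most $n^q$. By Cauchy–Schwarz and Plancherel's formula,
$$4\operatorname{dist}(\tau)^2\le\sum_{\lambda:\,q\ge1}(\dim\lambda)\|\hat\tau(\lambda)\|_{\rm HS}^2\le2\sum_{q\ge1}n^qe^{-qr/250}\le3n^{-3}.\qquad\square$$

We make the steps flat by revealing the trajectories of a few cards. The procedure is a variant of the density-restoring partition of Göös, Pitassi and Watson [9].

LEMMA 15. *Suppose that $H(\rho)\ge\log n!-n/\log^2n$, and let $r=\lceil1000\log n\rceil$. There are a random permutation $Y$ and a random set $V$ such that:*

(i) *the law of $Y$ is within $1/n$ of $\rho^r$;*

(ii) *given $V$, the law of $Y$ is invariant under right multiplication by even permutations supported on $V$;*

(iii) $\mathbb E(n-|V|)\le n/100$.

PROOF. Let $g_1,\dots,g_r$ be independent samples of $\rho$. We ask a sequence of questions, each about a single $g_i$, so the $g_i$ stay conditionally independent. We maintain a set $P$ of *pinned* cards, initially empty, whose positions at all times $0,\dots,r$ are known. With $N=n-|P|$, the unknown part of each $g_i$ is a bijection between two known $N$-sets. Let
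$$\Phi=r\log N!-\sum_{i=1}^rH(g_i)\ge0,$$
where the entropies are those of the current conditional laws.

Suppose that the unknown part of some $g_i$ violates (9) at $(S,\pi)$. Write $s=|S|$, and let $w$ be the conditional probability that $g_i|_S=\pi$. Ask whether this event holds. If it does, pin the $s$ cards involved, by following them forward and backward through the other $r-1$ permutations.

The first answer has entropy at most $w\log(e/w)$. Each of the other $r-1$ answers has at most $(N)_s$ possible values, while pinning decreases $r\log N!$ by $r\log(N)_s$. So the expected change in $\Phi$ is at most
$$w\log(e/w)-w\log(N)_s\le-ws/1000.$$
Thus $\Phi+|P|/1000$ is a supermartingale. Each step either pins a card or shrinks the set of possible outcomes, so the procedure stops after a bounded number of steps. At that point all $r$ unknown parts are flat, and
$$\mathbb E|P|\le1000rn/\log^2n=o(n).$$

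If $N\ge n/2$, let $V$ be the set of starting positions of the unpinned cards. Otherwise let $V$ be empty. Since $n-|V|\le2|P|$, we have (iii). Let $Y=g_r\cdots g_1a$, where $a$ is a uniform even permutation of $V$. Then (ii) holds, and (i) follows from Lemma 14 applied conditionally on the answers. □

PROOF OF THEOREM 5. Take $\rho=\nu^t$ from Proposition 13, and $(Y,V)$ from Lemma 15. Consider the walk with steps $Yu$, where $u\sim\nu^{t_0}$ is independent of $(Y,V)$. We couple two copies of this walk whose current states $x$ and $x'$ have the same sign.

Apply the same $u$ to both, and let $\pi=(ux)(ux')^{-1}$. This permutation is even, and the size $K$ of its support is the number of cards on which the two decks disagree. Let $K_V$ be the number of points of this support that lie outside $V$. Since $u$ takes each position to any given one with probability at most $2/n$, we have $\mathbb EK_V\le K/50$.

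Let $\beta$ be the first-return map of $\pi$ to $V$, extended by the identity off $V$. It differs from $\pi$ in at most $2K_V$ places. If $\beta$ is odd, then $K_V\ge1$, and we multiply $\beta$ by a transposition of $V$. Now $\beta$ is even and differs from $\pi$ in at most $4K_V$ places. Apply $Y$ to the first deck and $Y\beta$ to the second. By (ii) this is a valid coupling. The new discrepancy is conjugate to $\pi\beta^{-1}$, so the expected number of disagreements is at most $0.08K$.

After $\lceil\log n\rceil$ steps the two copies agree except with probability $1/n$. Start one at the identity and the other uniformly in $A_n$, and use (i). This shows that $\operatorname{dist}(\nu^T)\le n^{-1/2}$ for $T=\lceil\log n\rceil(rt+t_0)\le\Lambda^C$. Further convolution does not increase this distance. □

## 7. Colors, local moves and Cayley graphs.

PROOF OF THEOREM 2. The lower bound holds because $A_n$ is transitive on $\lfloor n/2\rfloor$-sets. By (1) with $M=\binom n{\lfloor n/2\rfloor}$, we have $t_{\rm ent}\le t_{\rm col}$. By (2), after $\lceil20\log n\rceil t_{\rm col}$ steps the walk has norm at most $2n^{-5}$ on mean-zero functions of $\lfloor n/2\rfloor$-sets. The functions on unordered pairs form a subrepresentation of the functions on these sets, so $t_2\le\lceil20\log n\rceil t_{\rm col}$. Now apply Theorem 1. □

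PROOF OF THEOREM 3. We may assume that $t_2<\infty$. Let $r_x$ be the probability that one step displaces position $x$. Then $\sum_xr_x\le s$. The pair $\{x,y\}$ is mixed at time $t_2$, so $\mathbb P(X_{t_2}x=x)\le1/4+2/n$, and hence $t_2r_x\ge1/2$.

The increment $H(X_t)-H(X_{t-1})$ is the mutual information between $g_t$ and $X_t$. Suppose that $g_t$ displaces some $x$ with $tr_x\le1/10$. The event $X_tx\ne x$ then has conditional probability at least $9/10$, and unconditional probability at most $1/10$. By Pinsker's inequality, the conditional law of $X_t$ has relative entropy at least $1$ with respect to its unconditional law. Therefore
$$H(X_t)-H(X_{t-1})\ge\frac1s\sum_{x:\,tr_x\le1/10}r_x.$$
Sum over $t\le t_2$. Each $x$ with $r_x\le1/10$ contributes at least $1/(20s)$, and there are at least $n-10s$ such $x$. So $H(X_{t_2})\ge n/(40s)\ge n^{0.99}$, and Theorem 5 applies to $\nu=\mu^{t_2}$ with $h=n/(40s)$. □

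PROOF OF THEOREM 4. Let $\mu$ hold with probability $1/2$ and otherwise choose a uniform element of $B$. Then $H(\mu)\ge\frac12\log|B|\ge n/3$ and $t_2\le\lceil4(\log n)/\gamma\rceil$. Theorem 5 gives $t_{\rm mix}\le(\log n)^C/\gamma$. The relaxation time of a reversible chain is at most $1+t_{\rm mix}/\log2$ ([13], Chapter 12), which gives the bound on the gap. The ball of radius $t_{\rm mix}$ contains more than half of $A_n$, so the diameter is at most $2t_{\rm mix}$. □

## 8. Open problems.

1. Can the factor $(\log n)^C$ in Theorem 1 be replaced by $C\log n$? This would be best possible, and it is the natural form of the question in [2] for a general shuffle.
2. By subadditivity, a law of entropy $h$ needs at least of order $(n\log n)/h$ steps to mix. Does Theorem 5 hold with $(n/h)(\log n)^C$ in place of $\Lambda^C$?
3. Suppose that $H(\nu)\ge\delta n\log n$ and that $\nu$ takes every pair to within $n^{-\delta}$ of uniform. Is the deck mixed after a number of steps that depends only on $\delta$?

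## References

[1] Alon, G. and Kozma, G. (2020). Comparing with octopi. *Ann. Inst. Henri Poincaré Probab. Stat.* **56**.

[2] Angel, O., Peres, Y. and Wilson, D. B. (2008). Card shuffling and Diophantine approximation. *Ann. Appl. Probab.* **18** 1215–1231.

[3] Babai, L. (1982). On the order of doubly transitive permutation groups. *Invent. Math.* **65**.

[4] Blumberg, O., Morris, B. and Oberschelp, H. (2023). Mixing time of the overlapping cycles shuffle. arXiv:2310.15438.

[5] Blumberg, O., Morris, B. and Senda, A. (2024). Mixing time of the torus shuffle. arXiv:2411.06006.

[6] Bourgain, J. and Gamburd, A. (2008). Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$. *Ann. of Math.* **167**.

[7] Diaconis, P. (1988). *Group Representations in Probability and Statistics*. IMS, Hayward, CA.

[8] Filmus, Y. (2016). An orthogonal basis for functions over a slice of the Boolean hypercube. *Electron. J. Combin.* **23**.

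[9] Göös, M., Pitassi, T. and Watson, T. (2020). Query-to-communication lifting for BPP. *SIAM J. Comput.* **49**.

[10] Helfgott, H. A. and Seress, Á. (2014). On the diameter of permutation groups. *Ann. of Math.* **179** 611–658.

[11] Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* **58** 13–30.

[12] Keevash, P. and Lifshitz, N. (2023). Sharp hypercontractivity for symmetric groups and its applications. arXiv:2307.15030.

[13] Levin, D. A. and Peres, Y. (2017). *Markov Chains and Mixing Times*, 2nd ed. Amer. Math. Soc., Providence, RI.

[14] Morris, B. (2009). Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain. *Ann. Probab.* **37**.

[15] OpenAI (2026). Optimal-order mixing of the Thorp shuffle. Preprint, github.com/openai/math.

[16] Parzanchevski, O. and Puder, D. (2020). Aldous' spectral gap conjecture for normal sets. *Trans. Amer. Math. Soc.* **373**.

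[17] Pyber, L. (1993). On the orders of doubly transitive permutation groups, elementary estimates. *J. Combin. Theory Ser. A* **62**.

[18] Ribet, K. A. (1975). On $\ell$-adic representations attached to modular forms. *Invent. Math.* **28**.

[19] Ruzsa, I. Z. (2009). Sumsets and entropy. *Random Structures Algorithms* **34**.

[20] Shang, C. (2026). Mixing time and logarithmic Sobolev inequalities for the torus shuffle. arXiv:2611.29602.
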